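# Nonlinear stability of hexagonal and finite-genus waves in the KP-II equation under localized perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the KP-II equation on the plane near its real nonsingular theta-function solutions. In genus two these include the hexagonal patterns observed in shallow water, and in higher genus they are typically quasi-periodic in space and time. Classical energy arguments do not apply to them, since the Hamiltonian is strongly indefinite and the neutral modes belong to the essential spectrum. We prove that every such wave, of any genus and amplitude, is nonlinearly stable under $L^2(\mathbb R^2)$-perturbations, up to a slow modulation of its phases. No nonresonance condition is imposed. The proof builds on the principle of coercivity at the cost of a derivative, due to Bukieda and de Rijk. We apply it to a conserved energy made of determinants of the heat operator, and we control the interaction of the phases by Wente's inequality.

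## 1. Introduction

Wave trains that cross in shallow water form hexagonal patterns which travel with little change of shape. The standard model for such weakly two-dimensional waves is the Kadomtsev–Petviashvili II (KP-II) equation
$$(u_t-6uu_x+u_{xxx})_x+3u_{yy}=0,\qquad X=(x,y)\in\mathbb R^2. \tag{1.1}$$
Segur and Finkel [24] proposed its genus-two solutions as a description of these patterns, and experiments [12] found them to be accurate and robust. It is natural to ask whether they survive a localized disturbance for all time.

These solutions belong to a larger family. Let $\Sigma$ be a compact Riemann surface of genus $g\ge1$ with an antiholomorphic involution that fixes $g+1$ ovals. Mark a point on one oval and choose a real local parameter there. Krichever's construction [2, 16] assigns to these data a positive definite matrix $B$, vectors $U,V,W\in\mathbb R^g$, and a constant $\bar w\in\mathbb R$; see Appendix A. Set $\Lambda X=Ux+Vy$ and
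$$\theta(z)=\sum_{n\in\mathbb Z^g}e^{-\pi n\cdot Bn+2\pi i n\cdot z},\qquad w_a(X)=\bar w-2\partial_x^2\log\theta(\Lambda X+a),\qquad a\in\mathbb R^g. \tag{1.2}$$
Then $\theta>0$ on $\mathbb R^g$, and $w_{a+Wt}$ solves (1.1). These *finite-genus waves* are the real nonsingular solutions classified by Dubrovin and Natanzon [8]. Genus one gives the cnoidal waves.

Nonlinear stability has been proved for the line soliton [20, 22]. For cnoidal waves, transverse spectral and linear stability were obtained in [13, 18], and [13] leaves the nonlinear problem open. Spectral stability of resonant Y-solitons was established recently [21]. In higher genus, Krichever [17] developed the spectral and perturbation theory with periodic boundary conditions, and Grinevich [11] considered inverse scattering for rapidly decaying perturbations. We know of no nonlinear stability theorem on the plane for $g\ge2$. We prove one here for all waves (1.2).

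### 1.1. Principle of diffusive stability

Bukieda and de Rijk [5] showed that cnoidal waves of the Korteweg–de Vries equation are stable under localized perturbations on the line. Their key observation is that a second variation without a spectral gap can still control the *derivative* of a space-dependent phase, together with the remainder. This suffices, because the nonlinear terms in the modulated energy are controlled by the same quantities.

To use this principle we need a suitable energy. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb R^2)$ and $\|\cdot\|=\|\cdot\|_2$. Let $\mathcal H=\{f\in L^2:f_y,f_{xx}\in L^2\}$. For vectors $\ell_1,\dots,\ell_g\in\mathbb R^2$ to be chosen, put
$$L_u=\partial_y-\partial_x^2+u,\qquad L_{j,u}=e^{-\ell_j\cdot X}L_u\,e^{\ell_j\cdot X},\qquad G_{j,u}=L_{j,u}^{-1},\qquad G_{j,a}=G_{j,w_a}.$$
With $\kappa=4\pi B^{-1}U$, our relative energy is
$$\mathcal E_a(v)=\frac12\|v\|^2-\sum_{j=1}^g\kappa_j\log\big|{\det}_2(1+vG_{j,a})\big|, \tag{1.3}$$
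where $\det_2$ is the regularized determinant [25]. Its second variation at $v=0$ is
$$\mathcal Q_a(f,\tilde f)=\langle f,\tilde f\rangle+\sum_j\kappa_j\operatorname{Tr}(fG_{j,a}\tilde fG_{j,a}).$$
The neutral directions are the components of $e_a=\nabla_aw_a$. The following result replaces the diffusive spectral stability condition of [5]. We set $D_n=n+(-1,1)^2$.

**Theorem 1.1 (Diffusive stability).** *There exist $\ell_1,\dots,\ell_g$ such that the following hold, uniformly in $a\in\mathbb R^g$.*

*(i) Each $L_{j,w_a}\colon\mathcal H\to L^2$ has a bounded inverse. The kernel $G_{j,a}(X,X')$ has a limit $\gamma_{j,a}(X)$ as $X'\to X$ with $y'>y$, and the vector of these limits is*
$$\gamma_a=-U-\tfrac1{2\pi}B\,\nabla_a\partial_x\log\theta(\Lambda X+a). \tag{1.4}$$

*(ii) For all real $f\in L^2$,*
$$\sum_{n\in\mathbb Z^2}\min_{c\in\mathbb R^g}\|f-c\cdot e_a\|^2_{L^2(D_n)}\le C\,\mathcal Q_a(f,f).$$

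*(iii) For all multi-indices $\beta$ and $\chi,\tilde\chi\in C_c^\infty(\mathbb R^2,\mathbb R^g)$,*
$$\big|\partial_a^\beta\big[\mathcal Q_a(\chi\cdot e_a,\tilde\chi\cdot e_a)\big]\big|\le C_\beta\|\nabla\chi\|\,\|\nabla\tilde\chi\|.$$

The functional (1.3) has several antecedents. Perturbation determinants serve as conserved quantities in [15]. Sum rules measure the distance to an isospectral torus in [7]. One-dimensional finite-gap potentials are extremals of the related Peierls–Fröhlich functional [1]. Exponentially decaying Green's functions attached to real ovals are familiar from the gaseous phases of dimer models [4, 14].

### 1.2. Main result

For a function $b\colon\mathbb R^2\to\mathbb R^g$ we write $w_b(X)=w_{b(X)}(X)$, and likewise $e_b$.

**Theorem 1.2 (Nonlinear modulational stability).** *Fix a family (1.2) and $m\in\mathbb N_0$. There exist $M,\delta>0$ with the following property. Let $a\in\mathbb R^g$, let $v_0\in L^2(\mathbb R^2)$ be real with $E_0:=\|v_0\|\le\delta$, and let $u$ be the global solution of (1.1) with $u(0)=w_a+v_0$, provided by Proposition 3.1. Then for each $t\in\mathbb R$ there is a smooth $\varphi(t)\in H^{m+1}(\mathbb R^2,\mathbb R^g)$ such that*
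$$\|u(t)-w_{a+Wt+\varphi(t)}\|+\|\nabla\varphi(t)\|_{H^m}\le ME_0. \tag{1.5}$$
*Furthermore, for every $t\in\mathbb R$ and every disk $D$ of radius $R\ge1$,*
$$\inf_{a'\in\mathbb R^g}\|u(t)-w_{a'}\|_{L^2(D)}\le MRE_0. \tag{1.6}$$

If $g=2$ and $U,V$ are linearly independent, the wave is a doubly periodic traveling pattern and the $w_{a'}$ are its translates. In this case (1.5) says that the solution stays close to the pattern displaced by the vector field $\Lambda^{-1}\varphi(t)$, whose gradient remains small.

### 1.3. Challenges

Three ingredients of [5] are unavailable here. First, the Hamiltonian of (1.1) is strongly indefinite, and combining it with a higher-order conserved quantity does not restore positivity, even in genus one [13]. Second, the waves are in general not periodic. There is then no Floquet–Bloch decomposition, and small divisors appear. Third, for $g\ge3$ the phases do not all come from translations, so the modulation cannot be removed by a change of variables. Since $\varphi$ itself need not be small, the modulated energy has to be compared with the second variations at all points of the torus $\mathbb T^g=\mathbb R^g/\mathbb Z^g$.

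### 1.4. Strategy of proof

Green's formula on one half of $\Sigma$ represents $\mathcal Q_a$ as an integral of squares, and Stokes' formula gives a completeness relation. Together they yield Theorem 1.1.

We then write $u=w_{a+\varphi}+\tilde v$. Theorem 1.1(iii) rules out the small divisors and lets us express $\mathcal E_a$, to leading order, as a quadratic form in $(\tilde v,\nabla\varphi)$ with coefficients depending on $\varphi$. To freeze these coefficients, we use a partition of unity on $\mathbb T^g$. The localized pieces of $\nabla\varphi$ are no longer gradients, but Wente's inequality shows that the defect is quadratically small. This gives coercivity, and conservation of $\mathcal E_a$ completes the argument.

### 1.5. Outline of paper

Section 2 derives the coercivity estimate from Theorem 1.1. Section 3 treats the relative energy and its modulation. Theorem 1.2 is proved in §4, and §5 lists further questions. Appendices A and B contain the proof of Theorem 1.1, and Appendix C treats the Cauchy problem. All constants are independent of $a$.

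## 2. Coercivity estimate

### 2.1. The torus of critical points

Since $(1+\xi^4+\eta^2)^{-1}$ is integrable, the map $X\mapsto\delta_X\in\mathcal H^*$ is bounded and continuous. We call a real $u\in L^\infty+L^2$ *admissible* if every $L_{j,u}\colon\mathcal H\to L^2$ is invertible. This is an open condition. For admissible $u$ the rows $G_{j,u}(X,\cdot)$ are bounded in $L^2$, so
$$\|fG_{j,u}\|_{\mathrm{HS}}\le C\|f\|\,\|G_{j,u}\|_{L^2\to\mathcal H}. \tag{2.1}$$

If $u$ is also bounded, transposition gives the same bound for the columns. Then $G_{j,u}-G_{j,a}=-G_{j,a}(u-w_a)G_{j,u}$ has a bounded continuous kernel, and we define
$$\gamma_j(u)=\gamma_{j,a}+\operatorname{diag}(G_{j,u}-G_{j,a}),\qquad \mathcal G(u)=u-\kappa\cdot\gamma(u)-\bar w-\kappa\cdot U. \tag{2.2}$$
By Theorem 1.1(i), these are independent of $a$. They depend smoothly on $u\in L^\infty$, and
$$\mathcal G'(u)f=f+\int K_u(\cdot,X')f(X')\,dX',\qquad K_u(X,X')=\sum_j\kappa_jG_{j,u}(X,X')G_{j,u}(X',X).$$
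The symmetric operator $\mathcal A(a)=\mathcal G'(w_a)$ represents $\mathcal Q_a$. From (1.4) and differentiation in $a$ we obtain
$$\mathcal G(w_a)=0,\qquad \mathcal A(a)e_a=0. \tag{2.3}$$

A small change of $\ell_j$ is a small perturbation of $L_{j,w_a}\colon\mathcal H\to L^2$. The Combes–Thomas argument therefore gives $\nu>0$ such that
$$a\mapsto e^{\nu|\cdot|}G_{j,a}(0,\cdot)\quad\text{and}\quad a\mapsto e^{\nu|\cdot|}G_{j,a}(\cdot,0)\quad\text{belong to }C^\infty(\mathbb T^g,L^2). \tag{2.4}$$
Note also that $G_{j,a}(X+Y,X'+Y)=G_{j,a+\Lambda Y}(X,X')$.

**Lemma 2.1 (Nondegeneracy of the phases).** *For every axis-parallel unit square $D$ and all $a,c\in\mathbb R^g$,*
$$|c|\le C\|c\cdot e_a\|_{L^2(D)},\qquad \operatorname{dist}(c,\mathbb Z^g)\le C\|w_{a+c}-w_a\|_{L^2(D)}.$$
*Consequently, for $\chi\in H^1(\mathbb R^2,\mathbb R^g)$,*
$$\|\chi\|\le C(\|\chi\cdot e_a\|+\|\nabla\chi\|),\qquad \|\operatorname{dist}(\chi,\mathbb Z^g)\|\le C(\|w_{a+\chi}-w_a\|+\|\nabla\chi\|). \tag{2.5}$$

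*Proof.* By compactness and translation covariance, it suffices to show that $a\mapsto w_a|_D$ is an injective immersion of $\mathbb T^g$. Formula (1.4) gives $e_a=4\pi B^{-1}\partial_x\gamma(w_a)$. By the chain rule, this expresses the $a$-derivatives of $w_a$ of order $n+1$ through those of order at most $n$.

Suppose that $w_{a+c}=w_a$ on $D$, hence everywhere by analyticity. Then all $a$-derivatives agree as well, so $c$ is a period of $(U\cdot\nabla)^2\log\theta$. This is a nonconstant Abelian function, whose polar set is the irreducible theta divisor. That divisor is invariant under no nontrivial translation of the Jacobian, so $c\in\mathbb Z^g$.

If $c\cdot e_a=0$ on $D$, the same induction shows that all $a$-derivatives of $c\cdot e_a$ vanish. Then every real multiple of $c$ is a period, and $c=0$. Finally, (2.5) follows from Poincaré's inequality on unit squares. ∎

### 2.2. Factorization of the second variation

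Let $\lambda_n=2\pi\Lambda^\top n\in\mathbb R^2$ for $n\in\mathbb Z^g$.

**Definition 2.2.** A family of real operators $T(a)$ is *quasi-local* if
$$T(a)=\sum_{n\in\mathbb Z^g}e^{2\pi in\cdot a}T_n,\qquad T_nf(X)=e^{i\lambda_n\cdot X}\int \mu_n(dY)f(X+Y),$$
with matrix-valued measures satisfying $\sum_n\langle n\rangle^N\int\langle Y\rangle^N|\mu_n|(dY)<\infty$ for all $N$. For a function $b$ we put $T(b)=\sum_ne^{2\pi in\cdot b}T_n$.

This class is closed under sums, products, and transposition. It contains multiplication by smooth periodic functions of $\Lambda X+a$, and it contains $\mathcal A(a)$ by (2.4). The operators $T(b)$ are uniformly bounded on $L^2$.

For a scalar function $\beta$, the difference $\beta(\cdot+Y)-\beta$ is bounded by $|Y|\|\nabla\beta\|_4$ in $L^4$ and by $C|Y|^{1/2}\|\nabla\beta\|_4$ in $L^\infty$. Hence
$$\|[T_n,\beta]f\|\le C_n\|\nabla\beta\|_4\|f\|,\qquad \|\nabla[T_n,\beta]f\|\le C_n\|\nabla\beta\|_4\big(\|f\|_4+\|\nabla f\|\big), \tag{2.6}$$
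where $C_n$ decays faster than any power of $|n|$.

**Lemma 2.3 (Factorization).** *There are quasi-local families $M_1(a)$ and $M_2(a)=M_2(a)^\top$ such that, for $\chi\in H^1(\mathbb R^2,\mathbb R^g)$,*
$$\mathcal A(a)(\chi\cdot e_a)=M_1(a)\nabla\chi,\qquad e_a\,M_1(a)\nabla\chi=-\operatorname{div}\big(M_2(a)\nabla\chi\big). \tag{2.7}$$

*Proof.* The identity $\chi(X+Y)-\chi(X)=\int_0^1Y\cdot\nabla\chi(X+sY)\,ds$ shows that every quasi-local $T$ satisfies $T\chi=(T1)\chi+T'\nabla\chi$ with $T'$ quasi-local. Together with (2.3), this gives $M_1$.

Apply the same decomposition to $\tilde\chi\mapsto M_1^\top(\tilde\chi e_{a,j})$. For scalar test functions and fixed $j,l$, we find
$$\mathcal Q_a(\tilde\chi e_{a,j},\chi e_{a,l})=\int\tilde\chi\,J(\Lambda X+a)\cdot\nabla\chi\,dX+\langle T(a)\nabla\tilde\chi,\nabla\chi\rangle,$$
with $T$ quasi-local and $J\in C^\infty(\mathbb T^g,\mathbb R^2)$. Taking Fourier coefficients in $a$ and using Theorem 1.1(iii), we get for every $N$
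$$\Big|\int\tilde\chi\,e^{i\lambda_n\cdot X}\hat J_n\cdot\nabla\chi\,dX\Big|\le C_N\langle n\rangle^{-N}\|\nabla\tilde\chi\|\,\|\nabla\chi\|.$$

The right-hand side is invariant under dilations and rotations. Thus $\hat J_n=0$ if $\lambda_n=0$. Otherwise we rescale $\lambda_n$ to $(1,0)$ and insert fixed test functions, which gives $|\hat J_n|\le C_N'\langle n\rangle^{-N}|\lambda_n|$. In the plane we may also let $\tilde\chi\to1$ locally with $\|\nabla\tilde\chi\|\to0$, so $\lambda_n\cdot\hat J_n=0$.

Therefore $J(\Lambda X+a)=\nabla^\perp[s(\Lambda X+a)]$ for some real $s\in C^\infty(\mathbb T^g)$, and the term containing $J$ equals $-\int s\,\nabla^\perp\tilde\chi\cdot\nabla\chi$. Summing over $j,l$ and symmetrizing yields $M_2$. ∎

### 2.3. Constant and slowly varying phases

Define
$$\mathcal M(a)=\begin{pmatrix}\mathcal A(a)&2M_1(a)\\0&M_2(a)\end{pmatrix}.$$
For $F=(\tilde v,\nabla\chi)$ and $f=\tilde v+\chi\cdot e_a$, Lemma 2.3 gives $\langle\mathcal M(a)F,F\rangle=\mathcal Q_a(f,f)$.

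**Lemma 2.4 (Constant phases).** *There is $\alpha>0$ such that, for all $F=(\tilde v,P)\in L^2$ with $\operatorname{curl}P=0$,*
$$\langle\mathcal M(a)F,F\rangle\ge2\alpha\|F\|^2-C\|\tilde ve_a+\operatorname{div}P\|_{H^{-1}}^2.$$

*Proof.* By density we may take $P=\nabla\chi$ with $\chi\in H^1$. Let $c_n$ be the minimizers in Theorem 1.1(ii) for $f=\tilde v+\chi\cdot e_a$. Two overlapping squares $D_n,D_{n'}$ share a unit square, so Lemma 2.1 bounds $|c_n-c_{n'}|^2$ by a constant times the sum of the two minima. Gluing the $c_n$ by a partition of unity, we obtain $\chi_*\in H^1$ with
$$\|f-\chi_*\cdot e_a\|^2+\|\nabla\chi_*\|^2\le C\mathcal Q_a(f,f).$$
With $\rho=\chi_*-\chi$, the left-hand side equals
$$\|F\|^2-2\langle\tilde ve_a+\Delta\chi,\rho\rangle+\|\rho\cdot e_a\|^2+\|\nabla\rho\|^2.$$
The last two terms control $\|\rho\|_{H^1}^2$ by (2.5), and Young's inequality finishes the proof. ∎

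We will use Wente's inequality [6, 26]: if $\nabla f_1,\nabla f_2\in L^2(\mathbb R^2)$, then
$$\|\nabla^\perp f_1\cdot\nabla f_2\|_{\dot H^{-1}}\le C\|\nabla f_1\|\,\|\nabla f_2\|. \tag{2.8}$$

**Proposition 2.5 (Coercivity at the cost of a derivative).** *Let $\tilde v\in L^2$, $\varphi\in H^2$, $b=a+\varphi$, $F=(\tilde v,\nabla\varphi)$, and $\varepsilon=\|F\|$. If $\varepsilon$ is sufficiently small and*
$$\|\Delta\varphi+\tilde ve_b\|\le\varepsilon^2, \tag{2.9}$$
*then $\langle\mathcal M(b)F,F\rangle\ge\alpha\varepsilon^2$.*

*Proof.* By (2.9), both $\|\nabla\varphi\|_{H^1}$ and $\|\nabla\varphi\|_4$ are $O(\varepsilon)$. Fix $r\in(0,1)$. Choose finitely many $\eta_i\in C^\infty(\mathbb T^g)$ with $\sum\eta_i^2=1$, each supported within distance $r$ of a point $a_i$, and put $\beta_i=\eta_i(b)$.

Commute $\beta_i$ through $\mathcal M(b)$ using (2.6). Where $\beta_i\ne0$ we have $|e^{2\pi in\cdot b}-e^{2\pi in\cdot a_i}|\le C|n|r$. Hence
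$$\langle\mathcal M(b)F,F\rangle\ge\sum_i\langle\mathcal M(a_i)\beta_iF,\beta_iF\rangle-Cr\varepsilon^2-C_r\varepsilon^3,$$
with $C$ independent of $r$.

Let $P_i$ be the curl-free part of $\beta_i\nabla\varphi$. The curl of $\beta_i\nabla\varphi$ is $\nabla^\perp\beta_i\cdot\nabla\varphi$, so (2.8) gives $\|\beta_i\nabla\varphi-P_i\|\le C_r\varepsilon^2$. Moreover,
$$\beta_i\tilde ve_{a_i}+\operatorname{div}P_i=\beta_i\tilde v(e_{a_i}-e_b)+\beta_i(\Delta\varphi+\tilde ve_b)+\nabla\beta_i\cdot\nabla\varphi.$$
The squared $L^2$-norms of these expressions sum to at most $Cr^2\varepsilon^2+C_r\varepsilon^4$. Applying Lemma 2.4 to each $(\beta_i\tilde v,P_i)$, we arrive at
$$\langle\mathcal M(b)F,F\rangle\ge(2\alpha-Cr-C_r\varepsilon)\varepsilon^2.$$
It remains to choose first $r$ and then $\varepsilon$ small. ∎

## 3. Nonlinear tracking scheme

### 3.1. The unmodulated perturbation

The perturbation $v(t)=u(t)-w_{a+Wt}$ satisfies
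$$v_t+v_{xxx}+3\partial_x^{-1}v_{yy}=\partial_x(6w_{a+Wt}\,v+3v^2), \tag{3.1}$$
which we read in Duhamel form. The theory in [3, 19] does not cover backgrounds without decay in $x$, so we prove the next result in Appendix C.

**Proposition 3.1 (Global existence).** *For $s\ge3$ and $v_0\in H^s$, equation (3.1) has a unique solution $v\in C(\mathbb R,H^s)$ with $v(0)=v_0$. For every $T>0$, the solution map extends uniquely to a continuous map $L^2\to C([-T,T],L^2)$. If $v_0\in\partial_xC_c^\infty$, then $v\in C^1(\mathbb R,L^2)$ and $v=\rho_x$ with $\rho\in C(\mathbb R,H^4)$.*

### 3.2. The relative energy

By (2.1), $\mathcal E_a(v)$ is smooth on the open set of $(a,v)\in\mathbb R^g\times L^2$ for which $u=w_a+v$ is admissible. We use the formula $d\log\det_2(1+T)=-\operatorname{Tr}(T(1+T)^{-1}dT)$, in which $T=vG_{j,a}$ gives $T(1+T)^{-1}=vG_{j,u}$. For bounded $u$ this yields
$$\mathcal E_a'(v)[f]=\langle\mathcal G(u),f\rangle,\qquad \mathcal E_a''(v)[f,f]=\langle\mathcal G'(u)f,f\rangle. \tag{3.2}$$
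For every admissible $u$, the third derivative is $-2\sum_j\kappa_j\operatorname{Tr}(fG_{j,u})^3$.

**Proposition 3.2 (Conservation of the relative energy).** *Let $v_0\in\partial_xC_c^\infty$. Then $\mathcal E_{a+Wt}(v(t))$ is constant on each time interval on which $u(t)$ is admissible.*

*Proof.* For $u=w_a+\rho_x$, set
$$p=\rho_y-2\partial_x\partial_y\log\theta(\Lambda X+a),\qquad \mathcal N=-u_{xxx}+6uu_x-3p_y,\qquad \dot w=W\cdot e_a,$$
so that $p_x=u_y$. If $\rho=0$, then $\mathcal N=\dot w$. Indeed, the difference is independent of $x$ by (1.1), and it is the $x$-derivative of a bounded function. We must show that
$$W\cdot\nabla_a\mathcal E_a(v)+\mathcal E_a'(v)[\mathcal N-\dot w]=0,\qquad v=\rho_x. \tag{3.3}$$
The left-hand side is continuous in $\rho\in H^4$, so we may assume $\rho\in C_c^\infty$.

Differentiating the determinants and using the resolvent identity twice, we find
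$$W\cdot\nabla_a\mathcal E_a(v)=-\sum_j\kappa_j\operatorname{Tr}(\dot w\,G_{j,a}vG_{j,u}vG_{j,a})=\int\dot w\,\big(\mathcal G(u)-\mathcal A(a)v\big).$$
Both $\mathcal G(u)$ and $\mathcal A(a)v$ are integrable, and $\int\dot w\,\mathcal A(a)v=0$ by (2.3). Thus the left-hand side of (3.3) equals $\int\mathcal G(u)\mathcal N$.

We show that the integrand is a divergence. Let $Z_u$ be the classical fundamental solution of $L_u$, which vanishes for $y<y'$; see [10]. For fixed $j$, the locally square-integrable function $\Gamma=e^{\ell_j\cdot(X-X')}G_{j,u}-Z_u$ solves $L_u\Gamma=0$ in $X$ and $L_u^\top\Gamma=0$ in $X'$. It is smooth by interior parabolic regularity in each variable. Put
$$\Gamma_n(x,y)=\partial_r^n\,\Gamma\big((x+\tfrac r2,y),(x-\tfrac r2,y)\big)\big|_{r=0},$$
so that $\Gamma_0=\gamma_j(u)$. In these coordinates the two equations give
$$\partial_y\Gamma=2\partial_x\partial_r\Gamma-\big(u(x+\tfrac r2,y)-u(x-\tfrac r2,y)\big)\Gamma.$$
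Differentiating in $r$, we obtain
$$\partial_y\Gamma_0=2\partial_x\Gamma_1,\qquad \partial_y\Gamma_1=2\partial_x\Gamma_2-u_x\Gamma_0,\qquad \partial_y\Gamma_3=2\partial_x\Gamma_4-3u_x\Gamma_2-\tfrac14u_{xxx}\Gamma_0.$$
It follows that
$$\Gamma_0\,\mathcal N=\partial_x(12u\Gamma_2-8\Gamma_4+6p\Gamma_1)+\partial_y(4\Gamma_3-6u\Gamma_1-3p\Gamma_0).$$
Also $\mathcal N$ is a divergence, and so is
$$u\,\mathcal N=\partial_x\big(\tfrac12u_x^2-uu_{xx}+2u^3+\tfrac32p^2\big)-3\partial_y(up).$$
Hence $\mathcal G(u)\mathcal N=\operatorname{div}\mathcal J(u)$ for an explicit flux $\mathcal J$, and $\operatorname{div}\mathcal J(w_a)=0$ by (2.3).

It remains to check that $\mathcal J(u)-\mathcal J(w_a)\in L^1$. Away from $\operatorname{supp}\rho$, this difference is a combination, with bounded coefficients, of derivatives at $X=X'$ of
$$\int G_{j,a}(X,Y)v(Y)G_{j,u}(Y,X')\,dY.$$
By interior regularity, all derivatives of $G_{j,a}(\cdot,Y)$ and $G_{j,u}(Y,\cdot)$ are square integrable at distance at least one from $\operatorname{supp}\rho$, uniformly in $Y\in\operatorname{supp}\rho$. The Cauchy–Schwarz inequality gives the claim, and (3.3) follows. ∎

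### 3.3. Modulating the relative energy

**Lemma 3.3 (Freezing the phases).** *Let $b=a+\varphi$ with $\varphi\in H^2$ and $\|\nabla\varphi\|_4$ sufficiently small. Then $w_b$ is admissible, $\|G_{j,w_b}\|_{L^2\to\mathcal H}\le C$, and*
$$\|\mathcal G(w_b)-M_1(b)\nabla\varphi\|\le C\|\nabla\varphi\|_4^2,\qquad \|\mathcal G'(w_b)-\mathcal A(b)\|_{L^2\to L^2}\le C\|\nabla\varphi\|_4^{1/2}. \tag{3.4}$$

*Proof.* Write $u=w_b$. On a disk of radius $R\ge1$, the oscillation of $b$ is at most $CR^{1/2}\|\nabla\varphi\|_4$. A partition of unity on this scale and Theorem 1.1(i) give
$$\|f\|_{\mathcal H}\le C\|L_{j,u}f\|+C\big(R^{-1}+R^{1/2}\|\nabla\varphi\|_4\big)\|f\|_{\mathcal H},$$
and likewise for $L_{j,u}^\top$. Fixing $R$ large proves the first two assertions.

Let $O(X)=\sup_{X'}e^{-\nu|X-X'|}|b(X')-b(X)|$. Morrey's inequality gives $O^4\le Ce^{-\nu|\cdot|}*|\nabla\varphi|^4$, so
$$\|O\|_4+\|O\|_\infty\le C\|\nabla\varphi\|_4.$$
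Fix $X$, and put $c=b(X)$ and $f=u-w_c$. By (2.4), the functions $G_{j,c}(X,\cdot)f$ and $fG_{j,c}(\cdot,X)$ have norm at most $CO(X)$.

We use (2.2) with base point $c$, together with
$$G_{j,u}-G_{j,c}=-G_{j,c}fG_{j,c}+G_{j,c}fG_{j,u}fG_{j,c}.$$
Since $f(X)=0$ and $|f-e_c\cdot(b-c)|\le C|b-c|^2$, we obtain
$$\Big|\mathcal G(u)(X)-\int K_{w_c}(X,X')\,e_c(X')\cdot\big(b(X')-b(X)\big)\,dX'\Big|\le CO(X)^2.$$
By (2.3) and (2.7), the integral equals $(M_1(b)\nabla\varphi)(X)$. This proves the first bound in (3.4).

The resolvent identity also shows that the row and the column of $G_{j,u}-G_{j,c}$ through $X$ have norm at most $CO(X)$. Hence the kernel of $\mathcal G'(u)-\mathcal A(b)$ has absolute row integrals at most $C\|\nabla\varphi\|_4$. Its absolute column integrals are bounded, by the symmetry of $K_u$ and Definition 2.2. Schur's test gives the second bound. ∎

**Proposition 3.4 (Expansion of the modulated energy).** *Let $b=a+\varphi$ with $\varphi\in H^2$, let $F=(\tilde v,\nabla\varphi)$, and assume that $\varepsilon=\|\tilde v\|+\|\nabla\varphi\|_{H^1}$ is sufficiently small. Then $w_b+\tilde v$ is admissible and*
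$$\big|\mathcal E_a(w_b+\tilde v-w_a)-\tfrac12\langle\mathcal M(b)F,F\rangle\big|\le C\varepsilon^{5/2}.$$

*Proof.* By Lemma 3.3 and a Neumann series, the potentials $w_b+s\tilde v$, $0\le s\le1$, are admissible with uniformly bounded inverses. We expand in $\tilde v$, using (3.2) and (3.4) and bounding the third derivative by (2.1). It then suffices to prove that
$$\mathcal R(\varphi):=\mathcal E_a(w_b-w_a)-\tfrac12\langle M_2(b)\nabla\varphi,\nabla\varphi\rangle$$
is bounded by $C\varepsilon^3$.

We estimate the $L^2$-gradient of $\mathcal R$ with respect to $\varphi$. Ladyzhenskaya's inequality gives $\|\nabla\varphi\|_4^2\le C\varepsilon\|\Delta\varphi\|$, and we discard all terms whose norm is at most $C\varepsilon\|\Delta\varphi\|$. Put $\beta_n=e^{2\pi in\cdot b}$. The first term of $\mathcal R$ has gradient $e_b\mathcal G(w_b)$. By (3.4) and (2.7), this reduces to
$$-\sum_n\beta_n\operatorname{div}(M_{2,n}\nabla\varphi). \tag{3.5}$$

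In the quadratic form $\frac12\langle M_2(b)\nabla\varphi,\nabla\varphi\rangle$, varying $\beta_n$ contributes at most $C\|\nabla\varphi\|_4^2$. As $M_{2,n}^\top=M_{2,n}$, the rest of its gradient is
$$-\sum_n\operatorname{div}\Big(\beta_nM_{2,n}\nabla\varphi+\tfrac12[M_{2,n},\beta_n]\nabla\varphi\Big).$$
By the product rule and (2.6), this also reduces to (3.5). Consequently,
$$|\mathcal R'(\varphi)[\chi]|\le C\varepsilon\|\Delta\varphi\|\,\|\chi\|.$$

Now let $\varphi_s=e^{s\Delta}\varphi$. The norm $\|\nabla\varphi_s\|_{H^1}$ does not increase, and $\varphi_s\to0$ in $H^2$, so $\mathcal R(\varphi_s)\to0$. Therefore
$$|\mathcal R(\varphi)|\le C\varepsilon\int_0^\infty\|\Delta\varphi_s\|^2\,ds=\tfrac12C\varepsilon\|\nabla\varphi\|^2.\qquad∎$$

### 3.4. Choice of modulation function

We measure the distance to the modulated waves by
$$d_a(v)^2=\inf_{\varphi\in H^1}\big(\|w_a+v-w_{a+\varphi}\|^2+\|\nabla\varphi\|^2\big). \tag{3.6}$$
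Taking $\varphi=0$ shows that $d_a(v)\le\|v\|$.

**Proposition 3.5 (Equivalence of energy and distance).** *The map $(a,v)\mapsto d_a(v)$ is continuous. There exist $\delta_0>0$ and $C_0\ge1$ such that, if $d_a(v)\le\delta_0$, then $w_a+v$ is admissible and*
$$C_0^{-1}d_a(v)^2\le\mathcal E_a(v)\le C_0\,d_a(v)^2. \tag{3.7}$$

*Proof.* The function $d_a$ is Lipschitz in $v$ with constant one. The $a$-derivative of $w_a-w_{a+\varphi}$ has norm at most $C\|\operatorname{dist}(\varphi,\mathbb Z^g)\|$. For near-minimizers of (3.6), this is at most $C(1+\|v\|)$ by (2.5). Continuity follows.

If $d_a(v)=0$, a minimizing sequence has a subsequence converging locally to a constant modulo $\mathbb Z^g$. Then $v=w_{a'}-w_a\in L^2$ for some $a'$, and Lemma 2.1 forces $v=0$. So assume $d_a(v)>0$.

For $\eta>0$, add $\eta\|\varphi\|^2$ to the functional in (3.6). The direct method gives a minimizer $\varphi\in H^1$. With $b=a+\varphi$ and $\tilde v=w_a+v-w_b$, it satisfies
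$$\Delta\varphi+\tilde ve_b=\eta\varphi,\qquad \|\eta\varphi\|\le\eta^{1/2}\|v\|.$$
In particular, $\varphi\in H^2$. As $\eta\to0$, the quantity $\varepsilon=\|(\tilde v,\nabla\varphi)\|$ tends to $d_a(v)$. For small $\eta$, condition (2.9) thus holds and $\|\nabla\varphi\|_{H^1}\le C\varepsilon$. Propositions 2.5 and 3.4 now give admissibility and
$$\tfrac12\alpha\varepsilon^2-C\varepsilon^{5/2}\le\mathcal E_a(v)\le C\varepsilon^2.$$
This implies (3.7) if $\delta_0$ is small. ∎

## 4. Nonlinear stability analysis

*Proof of Theorem 1.2.* Set $\delta=\delta_0/(2C_0)$ and $d(t)=d_{a+Wt}(v(t))$. First let $v_0\in\partial_xC_c^\infty$ with $E_0\le\delta$. The function $d$ is continuous and $d(0)\le E_0$. On any interval containing $0$ on which $d\le\delta_0$, Propositions 3.2 and 3.5 yield
$$d(t)^2\le C_0\,\mathcal E_{a+Wt}(v(t))=C_0\,\mathcal E_a(v_0)\le C_0^2E_0^2\le\tfrac14\delta_0^2.$$
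Hence $d$ never reaches $\delta_0$, and
$$d(t)\le C_0E_0\qquad\text{for all }t\in\mathbb R. \tag{4.1}$$
The space $\partial_xC_c^\infty$ is dense in $L^2(\mathbb R^2)$. By Proposition 3.1 and the continuity of $d_a$, estimate (4.1) extends to all $v_0\in L^2$ with $E_0\le\delta$.

We may assume $E_0>0$. For each $t$, choose $\varphi_*$ at which the functional in (3.6) is at most $4C_0^2E_0^2$, and let $\varphi(t)$ be its convolution with a fixed mollifier. Then
$$\|\varphi(t)-\varphi_*\|+\|\nabla\varphi(t)\|_{H^m}\le C_m\|\nabla\varphi_*\|.$$
Since $w_a(X)$ is uniformly Lipschitz in $a$, we obtain (1.5). For (1.6), take $a'$ to be the mean of $a+Wt+\varphi(t)$ over $D$ and apply Poincaré's inequality. ∎

## 5. Discussion and outlook

### 5.1. Asymptotic behavior

Theorem 1.2 does not describe the evolution of $\varphi$. We expect that $\nabla\varphi$ is governed at large scales by the Whitham equations and that it disperses. Local convergence to the torus of finite-genus waves is not addressed here, nor are uniform bounds in higher Sobolev norms.

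### 5.2. Degenerate curves and infinite genus

Our constants depend on $\Sigma$. Extending the result to soliton limits or to infinite genus would require control of the decay rate in (2.4) and of the constants in Lemma 2.1.

## Appendix A. Baker–Akhiezer functions

Let $A_0,\dots,A_g$ be the ovals, let $P_\infty\in A_0$ be the marked point, and let $1/k$ be the local parameter, with $k=k_1+ik_2$. The ovals cut $\Sigma$ into two planar domains. Let $\Sigma_+$ be the one on which $k_2>0$ near $P_\infty$.

The $j$-th $b$-cycle runs from $A_0$ to $A_j$ in $\Sigma_+$ and returns along its mirror image. The $a$-cycles are $A_1,\dots,A_g$, oriented opposite to $\partial\Sigma_+$. The holomorphic differentials $\omega=(\omega_1,\dots,\omega_g)$ with $\oint_{A_j}\omega_l=\delta_{jl}$ have period matrix $iB$. We use the following classical facts; see [2, Chapter 3], [16], and [9, Chapter II].

**(F1)** Let $p_1=k+O(k^{-1})$ and $p_2=k^2+O(k^{-1})$ be the Abelian integrals with a pole only at $P_\infty$ and zero $a$-periods. Their $b$-periods are $2\pi iU$ and $2\pi iV$. The differentials $dp_1,dp_2,\omega$ are real along the ovals.

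**(F2)** With $\mathfrak a(P)=\int_{P_\infty}^P\omega$ and $z=\Lambda X+a$, the functions
$$\psi^\pm(X;P)=e^{\pm(xp_1+yp_2)}\,\frac{\theta(z\pm\mathfrak a)}{\theta(z)}$$
satisfy $L_{w_a}\psi^+=0$ and $L_{w_a}^\top\psi^-=0$.

**(F3)** Let $\varpi=(1+O(k^{-2}))\,dk$ be the normalized inverse square of the prime form $E(P,P_\infty)$. It has no zeros and no other poles. The differential $\Psi(X,X')=\psi^+(X)\psi^-(X')\varpi$ is single-valued and holomorphic on $\Sigma\setminus\{P_\infty\}$, and real along the ovals.

**(F4)** Fay's identity [9, Corollary 2.12] gives $\Psi(X,X)=dp_1+\omega\cdot\nabla_a\partial_x\log\theta(z)$.

On $\Sigma_+$, the integrals $p_1,p_2$ are single-valued, and $\mathfrak a$ is single-valued modulo $\mathbb Z^g$. Their imaginary parts vanish on $A_0$. Writing $B_j$ for the $j$-th column of $B$, we have
$$\operatorname{Im}p_1=\pi U_j,\qquad \operatorname{Im}p_2=\pi V_j,\qquad \operatorname{Im}\mathfrak a=\tfrac12B_j\qquad\text{on }A_j. \tag{A.1}$$
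By the argument principle, $q=p_1$ is the classical parallel slit map. It takes $\Sigma_+$ conformally onto the upper half-plane minus disjoint horizontal slits $I_j=p_1(A_j)$. In particular, $U_j>0$.

Define
$$\zeta=2\operatorname{Im}(p_1,p_2),\qquad h=\operatorname{Im}\big(p_1-\tfrac12\kappa\cdot\mathfrak a\big),\qquad d\mathfrak m=|\varpi/dq|^2\,d^2q.$$
The function $h$ is harmonic and vanishes on all ovals, and $h=k_2(1+O(|k|^{-2}))$ near $P_\infty$. So $h>0$ in $\Sigma_+$, and by Hopf's lemma it vanishes exactly to first order at the boundary. By the Cauchy–Riemann equations, its inward flux through $A_j$ is $\kappa_j/2$.

We call $\sigma(z;P)$ an *amplitude* if it is smooth in $z\in\mathbb T^g$ and each $z$-derivative, including $\sigma$ itself, is bounded uniformly in $P\in\Sigma_+$.

**Lemma A.1 (Geometry of the slit domain).**

*(i) Along an upward vertical line in the $q$-plane that avoids the tips of the slits, $\operatorname{Re}p_2$ decreases, and it jumps strictly downward across each slit.*

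*(ii) For every amplitude $\sigma$ and $f\in L^1\cap L^2$,*
$$\int_{\Sigma_+}h\,\Big|\int f(X)\,e^{i\zeta\cdot X}\sigma(\Lambda X+a;P)\,dX\Big|^2d\mathfrak m\le C\|f\|^2.$$

*Proof.* A nontrivial real combination of $dp_1$ and $dp_2$ has at most $2g+1$ zeros. It changes sign at least twice on each of $A_1,\dots,A_g$, because its periods there vanish. Zeros off the ovals come in mirror pairs, and a multiple zero on an oval would also raise the count to $2g+2$. Hence all zeros are simple and lie on the ovals.

It follows that $dp_2/dq$ is never real in $\Sigma_+$. Its behavior at $P_\infty$ then gives $\operatorname{Im}(dp_2/dq)>0$. Thus $\operatorname{Re}p_2$ decreases upward and $\operatorname{Im}p_2$ increases to the right. By Hopf's lemma, $\operatorname{Re}p_2$ is strictly convex along the upper side of a slit and strictly concave along the lower side. The two sides agree at the tips, which proves (i).

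The monotonicity of $\operatorname{Im}p_2$ shows that $\zeta$ is injective outside finitely many horizontal lines. In a local coordinate, its Jacobian has modulus $4\operatorname{Im}(\overline{p_1'}p_2')$. This is positive in $\Sigma_+$ and comparable to $k_2$ near $P_\infty$. It vanishes exactly to first order on the ovals, since simplicity of the zeros means $p_1'p_2''-p_2'p_1''\ne0$ there. Hence $h\,d\mathfrak m\le C\,d^2\zeta$. Expanding $\sigma$ in a Fourier series in $z$ and applying Plancherel's theorem to each term gives (ii). ∎

## Appendix B. Spectral analysis

### B.1. Green's functions

For $P\in\overline{\Sigma_+}\setminus\{P_\infty\}$, define
$$Z(X,X')=\frac{\mathbf 1_{y>y'}}{\pi}\operatorname{Im}\int_{A_0}^{i\infty}\Psi(X,X'),\qquad G_P=Z-\frac1\pi\operatorname{Im}\int_{A_0}^P\Psi,$$
where the first path ends along a vertical ray. By (F3), these do not depend on the paths in $\overline{\Sigma_+}$. The kernel $G_P$ is harmonic in $P$, constant on each oval, and equal to $Z$ on $A_0$.

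*Proof of Theorem 1.1(i).* Near $P_\infty$ we have
$$\Psi=e^{k(x-x')+k^2(y-y')}(1+r)\,dk,\qquad r=r_1(X,X')k^{-1}+O(k^{-2}), \tag{B.1}$$
locally uniformly in $X,X'$. For $y>y'$, the kernel $Z$ is the integral of $\Psi/(2\pi i)$ over a line $k_1=\text{const}\gg1$. The term $1$ gives the heat kernel, the term $r_1/k$ gives a bounded error function, and the rest converges absolutely.

As $y-y'\downarrow0$, the contribution of $r$ tends to zero for $x\ne x'$. For $x<x'$, close the contour to the right. For $x>x'$, close it to the left and use that the residue of $\Psi$ at its only singularity vanishes. By (F2), it follows that $Z$, and hence each $G_P$, is a fundamental solution of $L_{w_a}$ in $X$ and of $L_{w_a}^\top$ in $X'$.

Choose a vertical line $\operatorname{Re}q=\alpha_j$ that meets $I_j$ and avoids all tips. Let $\beta_j$ be the midpoint of the jump of $\operatorname{Re}p_2$ across $I_j$ on this line, and set $\ell_j=(\alpha_j,\beta_j)$. Let $P\in A_j$. Arcs of ovals do not contribute to $\operatorname{Im}\int\Psi$. Thus $G_P$ is an integral over the part of the line above $I_j$ if $y>y'$, and over the part between the real axis and $I_j$ if $y<y'$.

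On the line, $|\Psi/dq|\le Ce^{\alpha_j(x-x')+(y-y')\operatorname{Re}p_2}$. By Lemma A.1(i), we have $\operatorname{Re}p_2-\beta_j\le-c(1+|q|^2)$ above $I_j$ and $\operatorname{Re}p_2-\beta_j\ge c$ below it, for some $c>0$. These inequalities persist on nearby vertical lines, which represent the same kernel. Therefore
$$\big|e^{-\ell_j\cdot(X-X')}G_P(X,X')\big|\le C|y-y'|^{-1/2}e^{-c'|X-X'|}.$$
By Schur's test this kernel defines a bounded operator on $L^2$, which is a two-sided inverse of $L_{j,w_a}$. It maps into $\mathcal H$ by parabolic regularity, so it is $G_{j,a}$. Finally, $\gamma_{j,a}=-\pi^{-1}\operatorname{Im}\int_{A_0}^{A_j}\Psi(X,X)$, and (1.4) follows from (F4) and (A.1). ∎

### B.2. Sum rule and completeness

We use the following products of Baker–Akhiezer functions; compare [17]:
$$\Phi=\psi^+\overline{\psi^-}=e^{i\zeta\cdot X}\mu,\qquad \mu=\frac{\theta(z+\mathfrak a)\,\theta(z-\bar{\mathfrak a})}{\theta(z)^2},\qquad Sf(P)=\int f\,\Phi\,dX.$$

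**Proposition B.1 (Sum rule and completeness).** *Let $\eta_R$ be a smooth cutoff on $\Sigma_+$, radial in $k/R$, that vanishes where $|k|\ge2R$ and equals one outside $\{|k|>R\}$. For real $f,\tilde f\in C_c^\infty$,*
$$\mathcal Q_a(f,f)=\frac4{\pi^2}\int_{\Sigma_+}h\,|Sf|^2\,d\mathfrak m, \tag{B.2}$$
$$\langle f,\tilde f\rangle=\lim_{R\to\infty}\frac2{\pi^2}\int_{\Sigma_+}\eta_R\operatorname{Im}\big(Sf\,\overline{S\tilde f_x}\big)\,d\mathfrak m. \tag{B.3}$$

*Proof.* Introduce the function and the one-form
$$\mathcal T(P)=\iint f(X)f(X')\,G_P(X,X')\,G_P(X',X),\qquad \vartheta=\iint f(X)\tilde f_x(X')\,G_P(X,X')\,d_PG_P(X',X).$$
We have $d_PG_P=-\pi^{-1}\operatorname{Im}\Psi$. In a local coordinate, $\Psi(X,X')\overline{\Psi(X',X)}=\Phi(X)\overline{\Phi(X')}|\varpi|^2$. Hence
$$\Delta\mathcal T\,d^2q=\frac2{\pi^2}|Sf|^2\,d\mathfrak m,\qquad d\vartheta=\frac1{\pi^2}\operatorname{Im}\big(Sf\,\overline{S\tilde f_x}\big)\,d\mathfrak m.$$

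On $A_0$ we have $\mathcal T=0$, since $Z(X,X')Z(X',X)=0$. On $A_j$ we have $\mathcal T=\operatorname{Tr}(fG_{j,a})^2$. The form $\vartheta$ vanishes along all ovals. The formulas of Green and Stokes give
$$\frac2{\pi^2}\int\eta_Rh|Sf|^2d\mathfrak m=\frac12\sum_j\kappa_j\operatorname{Tr}(fG_{j,a})^2+\int\mathcal T\,\Delta(\eta_Rh)\,d^2k, \tag{B.4}$$
$$\frac1{\pi^2}\int\eta_R\operatorname{Im}\big(Sf\,\overline{S\tilde f_x}\big)\,d\mathfrak m=-\int d\eta_R\wedge\vartheta. \tag{B.5}$$
The last integral in each line is supported in $R\le|k|\le2R$.

The same identities hold in the free case, which we mark by a superscript $0$. There $\Sigma_+$ is the half-plane, $r=0$ in (B.1), $h^0=k_2$, and $S^0f$ is the Fourier integral of $f$ at $\zeta^0=(2k_2,4k_1k_2)$. Since $d^2\zeta^0=8k_2\,d^2k$, Plancherel's theorem shows that the free versions of (B.4) and (B.5) tend to $\frac12\|f\|^2$ and $\frac12\langle f,\tilde f\rangle$. It remains to show that the two annular integrals have the same limits as in the free case.

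Let $R\le|k|\le2R$, and restrict $X,X'$ to a fixed compact set. Multiply all kernels by $N=|e^{-k(x-x')-k^2(y-y')}|$; these factors cancel in $\mathcal T$ and $\vartheta$. Integrate along $k_1+is$, upward from $k$ if $y>y'$ and downward otherwise. Then (B.1) gives
$$N|G_P-G_k^0|\le C\int_0^\infty\frac{e^{-|s^2-k_2^2||y-y'|}}{1+|k_1|+s}\,ds.$$
If the downward path leaves a fixed coordinate neighborhood of $P_\infty$, we complete it within a compact part of the surface. This contributes $O(e^{-k_2^2|y-y'|})$, which is covered by the same bound.

For $p=1,2$, Minkowski's inequality bounds the local $L^p$-norm of the left-hand side by
$$C\int_0^\infty\frac{ds}{(1+|s^2-k_2^2|)^{1/p}(1+|k_1|+s)}.$$
We split this integral at $k_2/2$ and $2k_2$, and we estimate $G_k^0$ by Plancherel's theorem in $x$. The result is
$$\|N(G_P-G_k^0)\|_{L^2}\le\frac{C\log R}{R},\qquad \|N(G_P-G_k^0)\|_{L^1}\le\frac{C\log R}{R(1+k_2)},\qquad \|NG_k^0\|_{L^2}^2\le\frac{C\log R}{1+k_2}.$$
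Since $N|\Psi/dk|\le C$ and $N|(\Psi-\Psi^0)/dk|\le C/R$, we conclude that
$$|\mathcal T-\mathcal T^0|+|\vartheta-\vartheta^0|\le\frac{C\log^2R}{R\,(1+k_2)^{1/2}},\qquad |\mathcal T^0|\le C\log R.$$

Now $d\eta_R$ and $\Delta(\eta_Rh)$ are $O(R^{-1})$, while $\Delta(\eta_R(h-k_2))=O(R^{-3})$. The annular integrals therefore differ from the free ones by $O(R^{-1/2}\log^2R)$. ∎

### B.3. Lower and upper bounds

*Proof of Theorem 1.1(ii).* Suppose that $\tilde f\in C_c^\infty$ and $\tilde fe_a=\operatorname{div}F$, where $F\in L^2$ has compact support. We claim that
$$\int_{\Sigma_+}h^{-1}|S\tilde f_x|^2\,d\mathfrak m\le C\big(\|\tilde f\|^2+\|F\|^2\big). \tag{B.6}$$
We have $S\tilde f_x=-\int\tilde f\,\partial_x\Phi$. Outside collar neighborhoods of the ovals, $h^{-1}$ and $\zeta$ are bounded, and Lemma A.1(ii) applies directly.

In the collar of $A_j$, put $\zeta_j=2\pi(U_j,V_j)$ and $\mu_j=e^{2\pi iz_j}\mu$. For $j=0$ we use the conventions $\zeta_0=0$ and $z_0=a_0=0$. Then
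$$\Phi=e^{-2\pi ia_j}e^{i(\zeta-\zeta_j)\cdot X}\mu_j,$$
and $\mu_j$ is smooth on $\mathbb T^g\times\overline{\Sigma_+}$, including at $P_\infty$. By (A.1) and the quasi-periodicity of $\theta$, the restriction of $\mu_j$ to $A_j$ is a $z$-independent multiple of $\theta(z+\mathfrak a)\theta(z-\mathfrak a)/\theta(z)^2$. So (F4) gives
$$\partial_x\mu_j=c(P)\cdot e_a\qquad\text{on }A_j,$$
where $c$ is smooth, and $c=O(|k|^{-2})$ at $P_\infty$.

Extend $c$ to the collar by projection onto $A_j$. Since $h$ dominates the distance to the boundary, $(\partial_x\mu_j-c\cdot e_a)/h$ is an amplitude there. The first component of $\zeta-\zeta_j$ is $O(h)$. The second is $O(h)$ away from $P_\infty$ and $O(|k|h)$ near it. Thus
$$\partial_x\Phi=e^{-2\pi ia_j}e^{i(\zeta-\zeta_j)\cdot X}\big(h\sigma+c\cdot e_a\big),\qquad |c|\,|\zeta-\zeta_j|\le Ch,$$
with an amplitude $\sigma$. In the term containing $c$, we insert $\tilde fe_a=\operatorname{div}F$ and integrate by parts. Lemma A.1(ii) then gives (B.6).

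Combining (B.2), (B.3), and (B.6) by the Cauchy–Schwarz inequality, we obtain
$$|\langle f,\tilde f\rangle|\le C\,\mathcal Q_a(f,f)^{1/2}\big(\|\tilde f\|+\|F\|\big),$$
first for $f\in C_c^\infty$ and then for $f\in L^2$.

Take a finite sum $\tilde f=\sum_n\tilde f_n$ with $\tilde f_n\in C_c^\infty(D_n)$ and $\int\tilde f_ne_a=0$. Then $\tilde f_ne_a=\operatorname{div}F_n$, with $F_n$ supported in $\overline{D_n}$ and $\|F_n\|\le C\|\tilde f_n\|$. By bounded overlap,
$$\Big|\sum_n\langle f,\tilde f_n\rangle\Big|\le C\,\mathcal Q_a(f,f)^{1/2}\Big(\sum_n\|\tilde f_n\|^2\Big)^{1/2}.$$
Such $\tilde f_n$ are dense in the orthogonal complement of the components of $e_a$ in $L^2(D_n)$. The assertion follows by duality. ∎

*Proof of Theorem 1.1(iii).* Let $\psi_j=\partial_{a_j}\psi^+$. Differentiating (F2) gives $e_{a,j}\psi^+=-L_{w_a}\psi_j$. Since $L_{w_a}^\top\overline{\psi^-}=0$, we get
$$e_{a,j}\Phi=\partial_x\big(\overline{\psi^-}\,\partial_x\psi_j-\psi_j\,\partial_x\overline{\psi^-}\big)-\partial_y\big(\overline{\psi^-}\psi_j\big).$$
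Near $P_\infty$, the function $\partial_{z_j}[\theta(z+\mathfrak a)/\theta(z)]$ and its $z$-derivatives are $O(|k|^{-1})$. This compensates the factor $p_1$ produced by $\partial_x$. Hence $e_{a,j}\Phi=\operatorname{div}(e^{i\zeta\cdot X}\sigma_j)$ with a vector-valued amplitude $\sigma_j$, and
$$S(\chi\cdot e_a)=-\sum_j\int e^{i\zeta\cdot X}\sigma_j(\Lambda X+a;P)\cdot\nabla\chi_j\,dX.$$
All $a$-derivatives have the same form. The polarized identity (B.2) and Lemma A.1(ii) complete the proof. ∎

## Appendix C. The Cauchy problem

*Proof of Proposition 3.1.* We adapt Bourgain's method [3]. A Galilean transformation reduces to the case $\bar w=0$.

*Function spaces.* Let $\sigma=\tau-\xi^3+3\eta^2/\xi$, where $(\tau,\xi,\eta)$ is dual to $(t,x,y)$. Let $P_N$, $N\in2^{\mathbb Z}$, project onto $N\le|\xi|<2N$. Let $Q_K$, $K\in2^{\mathbb N_0}$, project onto $K\le\langle\sigma\rangle<2K$. With norms in $L^2(\mathbb R^3)$, set
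$$c_N(v)=\sum_KK^{1/2}\|P_NQ_Kv\|+\langle N\rangle^{-1}\|\langle\sigma\rangle P_Nv\|,\qquad \|v\|_{\mathcal X}=\|c_N(v)\|_{\ell^2},\qquad \|F\|_{\mathcal Y}=\|\langle\sigma\rangle^{-1}F\|_{\mathcal X}.$$

We have $\mathcal X\subset C_b(\mathbb R,L^2)$. After a smooth time cutoff, the solution of the linear equation with data $v_0$ and forcing $F$ has $\mathcal X$-norm $\lesssim\|v_0\|+\|F\|_{\mathcal Y}$. This is the standard boundedness of truncated time integration from $B^{-1/2}_{2,1}$ to $B^{1/2}_{2,1}$ and from $L^2$ to $H^1$.

By [23], free solutions obey $\|v\|_{L^4(\mathbb R^3)}\lesssim\|v(0)\|$. The transfer principle and the Littlewood–Paley inequality then give $\|Q_Kv\|_{L^4}\lesssim K^{1/2}\|Q_Kv\|$ and $\mathcal X\subset L^4$. Finally, for three frequencies with sum zero,
$$|\sigma_1+\sigma_2+\sigma_3|=3|\xi_1\xi_2\xi_3|+\frac{3(\xi_1\eta_2-\xi_2\eta_1)^2}{|\xi_1\xi_2\xi_3|}. \tag{C.1}$$

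*The quadratic term.* We claim that
$$\|\partial_x(v_1v_2)\|_{\mathcal Y}\lesssim\|v_1\|_{\mathcal X}\|v_2\|_{\mathcal X}. \tag{C.2}$$
The second part of the norm and the output frequencies $N<1$ are controlled by $\|v_1v_2\|\le\|v_1\|_{L^4}\|v_2\|_{L^4}$. For the rest, we test against $v_3$ with $\sum_{N\ge1}\sup_KK\|P_NQ_Kv_3\|^2\le1$.

Localize $v_j$ to $(N_j,K_j)$, where by symmetry $N_1\le N_2$. Then $1\le N_3\lesssim N_2$, and $\max K_j\gtrsim H:=N_1N_2N_3$ by (C.1). The ratio $|\int v_1v_2v_3|/\prod\|v_j\|$ is bounded by a constant times each of
$$(K_iK_j)^{1/2}\quad(i\ne j),\qquad N_1^{3/4}\min(K_1,K_j)^{1/2}\max(K_1,K_j)^{1/4}. \tag{C.3}$$
The first is the $L^4$-estimate. The second holds for $j=3$, and also for $j=2$ if $N_1\le1$.

To verify the second bound, fix the frequency of the remaining factor. Then $\sigma_1+\sigma_j$ is quadratic in $\eta_1$, with leading coefficient of modulus $\gtrsim N_1^{-1}$. So $\xi_1,\eta_1,\tau_1$ range successively over sets of measure $\lesssim N_1$, $(N_1\max(K_1,K_j))^{1/2}$, and $\min(K_1,K_j)$. The Cauchy–Schwarz inequality gives the bound.

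We now sum over the $K_j$, including the factor $N_3$ from the derivative and using $N_3H^{-1/2}\lesssim N_1^{-1/2}$.

- If $K_2$ is largest, use (C.3) for the pair $(1,3)$. The sum over $K_3$ is $\sum\min(1,N_1^{3/4}K_3^{-1/4})\lesssim\min(N_1^{3/4},N_1^{1/4})$, and it is multiplied by $N_1^{-1/2}$.
- If $K_3$ is largest, the pair $(1,2)$ gives $N_1^{-1/2}\min(1,N_1^{3/4})$.
- If $K_1$ is largest, use $\|v_1\|\le\langle N_1\rangle K_1^{-1}c_{N_1}$. For $N_1\le1$, the pair $(1,2)$ gives $N_3N_1^{3/4}H^{-1/2}\lesssim N_1^{1/4}$. For $N_1>1$, the pair $(2,3)$ gives $N_3N_1\sum_{K_1\gtrsim H}K_1^{-1}\log(2K_1)\lesssim N_2^{-1}\log(2N_2)$.

In each case the factor is $\lesssim\min(N_1,N_1^{-1})^{1/4}$. Since $N_2\sim N_3$ or $N_2\sim N_1$, summation over the $N_j$ proves (C.2).

*The background.* Let $e=e^{i(\tau_0t+\xi_0x+\eta_0y)}$ with $\xi_0\ne0$, and let $\sigma_0$ be its modulation. Put $N_0=C(1+|\xi_0|+|\sigma_0/\xi_0|^{1/2})$. In $\partial_x(ev)$, the output frequencies $N\le N_0$ and the second part of the norm cost at most $CN_0\|v\|$. For $N>N_0$, identity (C.1) forces the input or the output modulation to be $\gtrsim|\xi_0|N^2$. Hence
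$$\|\partial_x(ev)\|_{\mathcal Y}\lesssim\big(N_0+|\xi_0|^{-1/2}\big)\|v\|_{\mathcal X}. \tag{C.4}$$
By (1.2), the background is a sum of such exponentials over $n\in\mathbb Z^g$. Their frequencies are $O(|n|)$, and their coefficients are $\xi_0^2$ times an exponentially decaying sequence. The factor $\xi_0^2$ absorbs all negative powers of $\xi_0$ in (C.4).

*Conclusion.* Rescale by $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$ with $\lambda\le1$. The data then have norm $\lambda^{1/2}\|v_0\|$, and by (C.4) the background term has norm $O(\lambda^{3/2})$ as a map $\mathcal X\to\mathcal Y$. For small $\lambda$, the contraction principle gives a solution that depends Lipschitz continuously on $v_0\in L^2$. Its time of existence depends only on $\|v_0\|$.

The estimates involve only moduli of Fourier transforms, so we may distribute the weight $\langle(\xi,\eta)\rangle^s$ over the factors. Thus $H^s$-regularity persists for a time depending only on $s$ and $\|v_0\|$. For $H^3$-solutions, the $L^2$-energy estimate for differences gives uniqueness, and
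$$\frac d{dt}\|v(t)\|^2=6\int(\partial_xw_{a+Wt})\,v^2\,dX.$$
Grönwall's inequality and iteration give global existence and the continuous extension to $L^2$.

Finally, the right-hand side of (3.1) is an $x$-derivative. For $v_0\in\partial_xC_c^\infty$, Duhamel's formula therefore gives $v=\rho_x$ with $\rho\in C(\mathbb R,H^4)$, and the equation shows that $v\in C^1(\mathbb R,L^2)$. ∎
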